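# Compact symmetric spaces are spectrally isolated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Riemannian metric which is $C^2$-close to a compact symmetric metric, and has the same Laplace spectrum on functions, is isometric to it. This settles the conjecture of Gordon, Schueth and Sutton on bi-invariant metrics. On the way we determine, on every compact symmetric space, the 1-forms and symmetric 2-tensors whose integrals over all closed geodesics vanish.

## 1. Results

Manifolds are closed and connected, metrics are smooth, and "symmetric" means globally symmetric. Two metrics are *isospectral* if their Laplacians on functions have the same eigenvalues with multiplicities.

**Theorem A.** *Let $(M,g_0)$ be a compact symmetric space. There is a $C^2$-neighbourhood of $g_0$, in the space of all metrics on $M$, in which every metric isospectral to $g_0$ is isometric to $g_0$.*

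The space may be reducible, have flat factors, or fail to be simply connected. Thus Theorem A covers every bi-invariant metric on every compact connected Lie group. It also shows that every continuous isospectral deformation of $g_0$ is trivial, since the set of parameters at which the metric is isometric to $g_0$ is open and closed.

A symmetric $p$-tensor has *zero energy* if its integral over every closed geodesic vanishes. It is *potential* if it equals $d^su$, where $d^s$ is the symmetrized covariant derivative. For $p=1$ this means exact, and for $p=2$ it means a Lie derivative of the metric. Potential tensors have zero energy.

**Theorem B.** *Let $M$ be a compact symmetric space and $p\in\{1,2\}$. Every zero-energy symmetric $p$-tensor on $M$ is potential if and only if $M$ is not a Riemannian product $S^m\times M'$ with $m\ge2$, where $M'$ may be a point.*

Formula (1) below describes all zero-energy tensors in the excluded cases.

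**Previous results.** Spectral isolation among all metrics was proved for round spheres by Tanno [Ta] and for flat metrics by Kuwabara [Ku]. In rank one it can also be approached through periodicity of the geodesic flow [DG, Ki]. For negatively curved manifolds there are local rigidity theorems of Sharafutdinov [Sh] and of DeWitt, Durham, Marshall Reber and O'Hare [DDMO].

Other results restrict the competing metrics. Gordon, Schueth and Sutton [GSS] proved that bi-invariant metrics are isolated among *left-invariant* metrics, and conjectured that they are isolated among all metrics. Lauret and Rodríguez [LR] record this expectation for symmetric spaces in general, and prove uniqueness within certain homogeneous families. Liu and Xu [LX] determine $\mathbb{CP}^n$ by its spectrum among *Kähler* manifolds.

Guillemin [Gu] found a first-order condition for isospectral deformations of symmetric spaces. Gasqui and Goldschmidt [GG2] showed that it has nontrivial solutions even on some reduced irreducible spaces, so it cannot by itself give Theorem A.

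Theorem B was known for flat tori and projective spaces [Mi, Ts], and for quadrics, Grassmannians and various products [GG1].

**What is new.** To my knowledge, Theorem A is new for every non-flat compact symmetric space of rank at least two. Theorem B extends the known cases to all compact symmetric spaces.

**Method.** Cao and He [CH] decide the linear stability of Perelman's entropy on symmetric spaces. They identify its second variation on transverse traceless tensors with that of the Hilbert action. Then, following Koiso, they view the Lichnerowicz Laplacian as a Casimir operator and compare its eigenvalues with twice the Einstein constant.

We use the Casimir comparison in §3, applied simultaneously to $M$ and to a totally geodesic product of spheres. We use the comparison with the Hilbert action in §6, applied to heat invariants. The idea of reducing zero-energy rigidity to Koiso's theorem through totally geodesic submanifolds is due to Gasqui and Goldschmidt [GG1]. The use of heat invariants for compactness in §4 follows Sharafutdinov [Sh]. Section 5 links the spectrum to individual closed geodesics.

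## 2. Notation and quoted facts

Laplacians are nonnegative and $n=\dim M$. We use standard structure theory from [He].

The space $M$ has a finite Riemannian cover $\widetilde M=M_0\times M_1\times\dots\times M_s$. Here $M_0$ is a flat torus or a point, and the other factors are simply connected and irreducible. Let $G$ be the identity component of the isometry group of $\widetilde M$, with Haar probability measure. It commutes with the deck transformations and acts transitively on $M$.

Fix $o\in M$, with stabilizer $K$ and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Give $\mathfrak g$ the invariant inner product that extends $g_0|_{\mathfrak p}$ and has $\mathfrak k\perp\mathfrak p$. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian. Restricted roots $\alpha\in\mathfrak a$ are normalized by $R(e,v)v=\langle\alpha,v\rangle^2e$ for $v\in\mathfrak a$, $e\in\mathfrak p_\alpha$. Put $m_\alpha=\dim\mathfrak p_\alpha$, $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$, and
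$$\Gamma=\{\xi\in\mathfrak a:\exp(\xi)o=o\},\qquad \Lambda=\{\nu\in\mathfrak a:\langle\nu,\Gamma\rangle\subset2\pi\mathbb Z\}.$$
Let $\Lambda^+$ be the dominant part of $\Lambda$, and let $F=\mathfrak a/\Gamma$ be the maximal flat through $o$.

Every closed geodesic has the form $t\mapsto x\exp(t\xi)o$, $0\le t\le1$, with $x\in G$ and $\xi\in\Gamma$ dominant. Vectors tangent to closed geodesics are dense in $TM$. A bar denotes the $G$-average of a tensor or operator.

**(F1) Spherical harmonics** [He, Tak]. We have $L^2(M)=\bigoplus_{\omega\in\Lambda^+}V_\omega$, where $V_\omega$ is irreducible of highest weight $\omega$. On $V_\omega$ the Laplacian $\Delta$ equals $\lambda(\omega)=|\omega+\rho|^2-|\rho|^2$. Let $P_\omega$ be the projection onto $V_\omega$, and zero if $\omega\notin\Lambda^+$. Put
$$d_\omega=\dim V_\omega,\qquad \tau_\omega(B)=d_\omega^{-1}\operatorname{Tr}(P_\omega BP_\omega).$$
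If $B$ is a differential operator of order at most $m$, then $\tau_\omega(B)$ is the eigenvalue of $\bar B$ on $V_\omega$. It is a polynomial in $\omega$ of degree at most $m$. If the principal symbol $\sigma_B$ is even, the part of degree $m$ is $\int_G\sigma_B(x\cdot\omega)\,dx$, where $\omega\in T_oM$.

**(F2) Casimir operator** [Ko]. On tensor fields, the Lichnerowicz Laplacian $\Delta_L$ is the Casimir operator of $\mathfrak g$.

**(F3) Koiso's theorem** [Ko; GG1, Ch. II]. Let $M$ be simply connected and irreducible, with $\mathrm{Ric}=\kappa g_0$. The space of divergence-free, trace-free solutions of $\Delta_Lh=2\kappa h$ is zero, except on
$$SU(m),\quad SU(m)/SO(m),\quad SU(2m)/Sp(m)\quad(m\ge3),\qquad E_6/F_4,$$
and on $SU(a+b)/S(U(a)\times U(b))$ with $a,b\ge2$. In these cases its complexification is a sum of irreducible constituents of $\mathfrak g_{\mathbb C}$.

**(F4) Spheres.** On $\mathbb{RP}^m$, $m\ge2$, zero-energy tensors of degree 1 or 2 are potential [Mi, GG1]. Hence the divergence-free zero-energy $p$-tensors on $S^m$ are exactly the divergence-free tensors that are odd under the antipodal map. Call this space $\mathcal O^p(S^m)$.

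Apart from the Killing forms and the metric, which are even, every irreducible module of divergence-free tensors of degree 1 or 2 on $S^m$ has highest weight $(l,\dots)$ with $l\ge2$ [Bo]. So on each irreducible summand of $\mathcal O^p(S^m)$, the generator of a unit-speed plane rotation has an eigenvalue $\sqrt{-1}\,l$ with $l\ge2$.

**(F5) Heat invariants** [Gi, BGØ]. Up to nonzero universal factors, the coefficients of the small-time expansion of the heat trace are
$$a_0=\operatorname{vol},\qquad a_1=\int\mathrm{scal},\qquad a_2=\int\big(5\,\mathrm{scal}^2-2|\mathrm{Ric}|^2+2|\mathrm{Rm}|^2\big),$$
$$a_k=\int\big((k^2-k-1)|\nabla^{k-2}\mathrm{scal}|^2+2|\nabla^{k-2}\mathrm{Ric}|^2+\mathcal C_k\big)\qquad(k\ge3).$$
Here $\mathcal C_k$ is a combination of complete contractions of weight $2k$ with at least three curvature factors. For a connection Laplacian on a line bundle, the first two coefficients do not depend on the connection. Heat expansions of smooth families may be differentiated in the parameter [BGV, Ch. 2].

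**(F6) Compactness and gauge.** A set of mutually isospectral metrics on $M$ with uniformly bounded sectional curvature is $C^\infty$-precompact modulo diffeomorphisms [Zh]. If $g_j\to g_0$ smoothly, then after applying diffeomorphisms we can arrange that $g_j\to g_0$ smoothly and $\operatorname{div}_{g_0}g_j=0$ for large $j$ [Eb].

## 3. Zero-energy tensors

Let $Z^p(M)$ be the space of zero-energy symmetric $p$-tensors, $p=1,2$, complexified when convenient. It is closed and $G$-invariant. Totally geodesic isometric immersions pull back zero-energy tensors to zero-energy tensors, and potentials to potentials.

Every tensor is uniquely an $L^2$-orthogonal sum of a potential and a divergence-free tensor. Let $Z^p_0$ be the divergence-free part of $Z^p$. Write $\mathcal K(Y)$ for the Killing forms of $Y$, and $\theta\cdot X=\theta\otimes X+X\otimes\theta$.

Let $I$ be the set of $i\ge1$ for which $M_i$ is a sphere, and let $\mathcal K_i=\bigoplus_{l\ne i}\mathcal K(M_l)$. We shall prove
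$$Z_0^1(\widetilde M)=\bigoplus_{i\in I}\mathcal O^1(M_i),\qquad Z_0^2(\widetilde M)=\bigoplus_{i\in I}\Big(\mathcal O^2(M_i)\oplus\mathcal O^1(M_i)\cdot\mathcal K_i\Big).\tag{1}$$
The inclusions $\supset$ are immediate, because Killing forms are coclosed and are constant on the velocity of each geodesic.

### 3.1 Products

**Lemma 1.** *Let $Y$ be a compact symmetric space or a point, $T$ a flat torus, and $h\in Z^p(Y\times T)$. Then $h$ minus its $T$-average is potential. In particular $Z^p_0(T)=0$.*

*Proof.* It suffices to treat one Fourier mode $h=h_\nu e^{i\langle\nu,t\rangle}$ with $\nu\ne0$. Choose a lattice vector $\zeta$ of $T$ with $\langle\nu,\zeta\rangle\neq0$.

By subtracting a potential in the same mode we can arrange $h(\zeta,\cdot)=0$. For $p=1$ this is clear. For $p=2$, solve
$$i\langle\nu,\zeta\rangle u+d(u(\zeta))=2h(\zeta,\cdot),$$
first for $u(\zeta)$ and then for $u$, and subtract $d^su$.

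If $\gamma$ is a closed geodesic of period 1, then $\gamma(t)+qt\zeta$ is a closed geodesic for every rational $q$. The zero-energy conditions for these geodesics say that all Fourier coefficients of $h(\dot\gamma,\dots,\dot\gamma)$ vanish. By density, $h=0$.

Finally, a parallel zero-energy tensor on $T$ is zero. ∎

**Lemma 2.** *For compact symmetric spaces $Y,Y'$ we have, modulo potentials,*
$$Z^1(Y\times Y')=Z^1(Y)+Z^1(Y'),$$
$$Z^2(Y\times Y')=Z^2(Y)+Z^2(Y')+Z^1(Y)\cdot\mathcal K(Y')+\mathcal K(Y)\cdot Z^1(Y').$$

*Proof.* Let $h\in Z^p(Y\times Y')$. By Lemma 1, the divergence-free part of $h|_{Y\times\{y'\}}$ is constant as $y'$ moves along a closed geodesic. By density it is independent of $y'$. The potential part has a primitive depending smoothly on $y'$. So after subtracting a potential and an element of $Z^p(Y)$, the tensor $h$ restricts to zero on each $Y\times\{y'\}$.

Suppose $p=1$. On the product of $Y$ with a closed geodesic, $h=f(y,t)\,dt$ with $\int f\,dt=0$. By Lemma 1 this form is exact, so $f$ is independent of $y$. Hence $h\in Z^1(Y')$.

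Suppose $p=2$. Make the same reduction with the factors exchanged. This preserves the first reduction, since the new primitive has only $Y'$-components. Now $h$ is a section of $T^*Y\boxtimes T^*Y'$.

For closed geodesics $\gamma,\gamma'$ put $f(s,t)=h(\dot\gamma(s),\dot\gamma'(t))$. By Lemma 1, $f\,ds\cdot dt$ is potential on a flat 2-torus. It follows that $f=a'(s)+b'(t)$ with $a,b$ periodic. Thus
$$\partial_s\partial_tf=0,\qquad\iint f=0.$$

By density, the first identity gives $(d_Y^s\otimes d^s_{Y'})h=0$. The operator $d^s$ is injective on the orthogonal complement of the Killing forms. So the component of $h$ orthogonal to the Killing forms in both variables vanishes, and
$$h=\sum\theta_a\cdot X'_a+\sum X_b\cdot\theta_b',$$
where $X_b$ and $X'_a$ are bases of $\mathcal K(Y)$ and $\mathcal K(Y')$.

Let $\mathcal I$ denote integration over closed geodesics. It is injective on Killing forms. The second identity reads
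$$\sum\mathcal I\theta_a\otimes\mathcal IX_a'+\sum\mathcal IX_b\otimes\mathcal I\theta'_b=0.$$
Hence $\mathcal I\theta_a\in\mathcal I\mathcal K(Y)$. Moving Killing terms to the second sum, we may assume $\mathcal I\theta_a=0$. Then $\mathcal I\theta_b'=0$ as well. ∎

For a Killing form $X$ we have $df\cdot X=2d^s(fX)$. So Lemma 2 and induction reduce (1) to the individual factors. By Lemma 1 and (F4), **formula (1) holds for products of spheres and tori.**

It remains to prove $Z_0^p(M)=0$ when $M$ is simply connected, irreducible and not a sphere. We assume this in §§3.2–3.4.

### 3.2 Good and bad roots

Put $\beta^\vee=2\beta/|\beta|^2$. Call a root $\alpha$ *good* if $\langle\alpha,\beta^\vee\rangle$ is odd for some root $\beta$, and *bad* otherwise.

For a unit vector $e\in\mathfrak p_\alpha$, define the unit vector $e'\in\mathfrak k$ by $[v,e]=\langle\alpha,v\rangle e'$ for $v\in\mathfrak a$. Then $[e,e']=\alpha$. The vectors $\alpha,e,e'$ span a copy of $\mathfrak{su}(2)$ that commutes with $\alpha^\perp\subset\mathfrak a$. This gives a totally geodesic isometric immersion
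$$\iota_e:Y_e=S^2\times T_\alpha\to M,\qquad T_\alpha=\alpha^\perp/(\Gamma\cap\alpha^\perp),$$
tangent to $\mathfrak a\oplus\mathbb Re$. The sphere has curvature $|\alpha|^2$. In particular $\pi\alpha^\vee\in\Gamma$, and the antipode of the base point maps to $\exp(\frac\pi2\alpha^\vee)o$.

**Lemma 3.** *If $\alpha$ is good and $h\in Z^p(M)$, then $\iota_e^*h$ is potential.*

*Proof.* Some integer combination $\xi$ of $\pi\alpha^\vee$ and $\pi\beta^\vee$ satisfies $\langle\alpha,\xi\rangle=\pi$. Then $t_0=\frac\pi2\alpha^\vee-\xi$ lies in $\alpha^\perp$. By $SU(2)$-equivariance,
$$\iota_e(-y,t)=\iota_e(y,t+t_0).$$
So the $T_\alpha$-average of $\iota_e^*h$ is even under the antipodal map of $S^2$. By (1) for $S^2\times T_\alpha$, this average is potential. Now apply Lemma 1. ∎

The set of good roots is invariant under the Weyl group, which acts irreducibly on $\mathfrak a$. Therefore
$$\sum_{\alpha>0\text{ good}}m_\alpha\langle\alpha,v\rangle\langle\alpha,w\rangle=c\,\langle v,w\rangle\qquad(v,w\in\mathfrak a)\tag{2}$$
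for a constant $c$.

In an irreducible root system, the only bad roots are the longest roots of $C_r$ and $BC_r$, $r\ge1$. Type $C_1$ corresponds to spheres, which we have excluded. Hence $c>0$.

If bad roots exist, rescale so that they are $\pm e_1,\dots,\pm e_r$ for an orthonormal basis $e_i$ of $\mathfrak a$. The good roots then have the form $(\pm e_i\pm e_l)/2$ or $\pm e_i/2$. So
$$|\langle\alpha,e_i\rangle|\le\tfrac12\quad\text{for good }\alpha.\tag{3}$$
Since $2e_i$ and $e_i\pm e_l$ are not roots, the spaces $\mathbb Re_i\oplus\mathfrak p_{e_i}$ are mutually commuting Lie triple systems of constant curvature 1. They give a totally geodesic immersion
$$\Sigma=(S^m)^r\to M,\qquad m=1+m_{e_i}\ge2,$$
equivariant under $G_\Sigma=\mathrm{Spin}(m+1)^r$.

If there are no bad roots, put $\Sigma=F$. In both cases the Einstein constants satisfy $\kappa_M=\kappa_\Sigma+c$.

### 3.3 The Casimir comparison

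On an Einstein manifold with constant $\kappa$, define
$$\mathcal Eh=d^*dh\quad(p=1),\qquad\mathcal Eh=2\,\mathrm{Ric}'(h)-2\kappa h\quad(p=2),$$
where $\mathrm{Ric}'$ is the linearized Ricci tensor. The operator $\mathcal E$ annihilates potentials, and
$$\mathcal Eh\equiv\big(\Delta_L-2(p-1)\kappa\big)h\quad\text{modulo potentials}.\tag{4}$$

**Lemma 4.** *For $h\in Z^p(M)$ we have $(\mathcal E_Mh)|_\Sigma=\mathcal E_\Sigma(h|_\Sigma)$.*

*Proof.* By equivariance it suffices to evaluate both sides on $v\in\mathfrak a$. Use an orthonormal basis $\{e\}$ adapted to $\mathfrak p=\mathfrak a\oplus\bigoplus_{\alpha>0}\mathfrak p_\alpha$. The basis vectors in $\mathfrak a$ and in the bad root spaces span $T_o\Sigma$.

For $p=1$ we have $d^*dh(v)=-\sum_e(\nabla_edh)(e,v)$. The terms from good roots vanish by Lemma 3, which proves the claim.

For $p=2$ we have $2\mathrm{Ric}'(h)(v,v)=\sum_er(e)$, where
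$$r(e)=2(\nabla^2_{e,v}h)(v,e)-(\nabla^2_{e,e}h)(v,v)-(\nabla^2_{v,v}h)(e,e).$$
Each $r(e)$ can be computed in any totally geodesic submanifold tangent to $v$ and $e$. By Lemma 1, $h|_F=\mathcal L_Xg_F$ for a vector field $X$ on $F$. So the terms with $e\in\mathfrak a$ sum to zero.

Let $e\in\mathfrak p_\alpha$ with $\alpha$ good. By Lemma 3, $\iota_e^*h=\mathcal L_Wg_{Y_e}$ for a vector field $W$ on $Y_e$. Hence
$$r(e)=2(\mathcal L_W\mathrm{Ric}_{Y_e})(v,v)=4\langle\alpha,v\rangle\langle\alpha,\nabla_vW\rangle.$$
The flat torus in $Y_e$ tangent to $\mathfrak a$ finitely covers $F$. On it, the tangential part of $W$ differs from the lift of $X$ by a Killing field, and Killing fields of a flat torus are parallel. We may therefore replace $\nabla_vW$ by $\nabla_vX$.

By (2), the good roots contribute $4c\langle v,\nabla_vX\rangle=2c\,h(v,v)$ in total. Since $c=\kappa_M-\kappa_\Sigma$, the lemma follows. ∎

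**Lemma 5.** *The operator $\mathcal E_M$ vanishes on $Z^p(M)$.*

*Proof.* By Peter–Weyl and (F2), it suffices to treat an eigenspace $V\subset Z^p(M)$ of $\Delta_L$, with eigenvalue $\mu$. Let $\Phi:V\to Z_0^p(\Sigma)$ be restriction followed by projection onto the divergence-free part.

If $\Phi=0$, Lemma 4 gives $(\mathcal E_Mh)|_\Sigma=0$ for all $h\in V$. Since $V$ is $G$-invariant and every tangent vector is conjugate into $\mathfrak a$, we get $\mathcal E_MV=0$.

Suppose $\Phi\ne0$. Then $\Sigma=(S^m)^r$. Choose an irreducible $G_\Sigma$-submodule $U\subset V$ on which $\Phi$ is injective. Let $\mu_\Sigma$ be its Casimir eigenvalue for the inner product induced from $\mathfrak g$. This is the inner product used in (F2) for $\Sigma$, because an invariant form on $[T_o\Sigma,T_o\Sigma]$ is determined by its values on $T_o\Sigma$. Lemma 4 and (4) give
$$\mu=\mu_\Sigma+2(p-1)c\le\mu_\Sigma+2c.\tag{5}$$

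By (1) for $\Sigma$ and (F4), $U$ contains a unit vector $w$ of $\mathfrak a$-weight $\nu$ with $|\langle\nu,e_i\rangle|\ge2$ for some $i$. For each unit vector $e\in\mathfrak p_\alpha$,
$$|\langle\alpha,\nu\rangle|=|\langle[e,e']w,w\rangle|\le\|ew\|^2+\|e'w\|^2 .$$
Now $\mu=\sum\|Xw\|^2$, summed over an orthonormal basis of $\mathfrak g$. We may choose this basis to contain a basis of $\mathfrak g_\Sigma$ and the pairs $e,e'$ for all good positive roots. By (3) and (2),
$$\mu\ge\mu_\Sigma+\sum_{\alpha>0\text{ good}}m_\alpha|\langle\alpha,\nu\rangle|\ge\mu_\Sigma+2c\,|\langle\nu,e_i\rangle|\ge\mu_\Sigma+4c.$$
This contradicts (5). ∎

### 3.4 Infinitesimal Einstein deformations

For $p=1$, Lemma 5 shows that zero-energy forms are closed, hence exact.

Let $h\in Z_0^2(M)$. Then
$$0=\mathcal Eh=\Delta_Lh-\nabla^2\operatorname{tr}h-2\kappa h.$$
Taking the trace gives $\Delta\operatorname{tr}h=\kappa\operatorname{tr}h$. Lichnerowicz's bound $\lambda_1>\kappa$ then yields
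$$\operatorname{tr}h=0,\qquad\Delta_Lh=2\kappa h.\tag{6}$$

Suppose $Z_0^2(M)\neq0$. By (F3), $M$ is on Koiso's list, and there is a nonzero equivariant map $X\mapsto h_X$ from $\mathfrak g_{\mathbb C}$ to the trace-free zero-energy tensors. It has the form
$$h_X(xv,xv)=\langle X,\mathrm{Ad}(x)\varphi(v)\rangle\qquad(x\in G,\ v\in\mathfrak p),$$
where $\varphi:\mathfrak p\to\mathfrak g_{\mathbb C}$ is a nonzero, trace-free, $K$-equivariant quadratic map. Zero energy means that $\mathrm{Ad}(\exp tv)\varphi(v)$ has mean zero whenever $v$ is tangent to a closed geodesic.

The first four entries of the list have root systems of type $A_r$ with $r\ge2$, so all roots are good. For $v\in\mathfrak a$, the function $t\mapsto\mathrm{Ad}(\exp t)\varphi(v)$ on $\mathfrak a$ is $\Gamma$-periodic, and its frequencies are roots or zero. A good root does not belong to $\Lambda$, because $\pi\beta^\vee\in\Gamma$ for all roots $\beta$. So the function is constant, and zero energy gives $\varphi=0$.

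For the Grassmannians, identify $\mathfrak p$ with the complex $a\times b$ matrices. The central circle of $K$ has weights $\pm1$ on $\mathfrak p_{\mathbb C}$, weight $0$ on $\mathfrak k_{\mathbb C}$, and weights $0,\pm2$ on $S^2\mathfrak p_{\mathbb C}$. The zero-weight part of $S^2\mathfrak p_{\mathbb C}$ is $\mathfrak{gl}_a\otimes\mathfrak{gl}_b$. Since $\varphi$ is trace-free, Schur's lemma gives
$$\varphi(v)=\operatorname{diag}\big(c_1(vv^*)_0,\ c_2(v^*v)_0\big),$$
where the subscript denotes the trace-free part.

Take $v=E_{11}$. Its geodesic is closed, and $\exp(tv)$ moves only coordinates $1$ and $a+1$. So the diagonal entries of $\mathrm{Ad}(\exp tv)\varphi(v)$ in positions $2$ and $a+2$ are the constants $-c_1/a$ and $-c_2/b$. Again $\varphi=0$.

These contradictions prove (1).

### 3.5 Proof of Theorem B

Return to a general $M$. Lift $h\in Z_0^p(M)$ to $\widetilde M$ and write $h=\sum_{i\in I}h^{(i)}$ according to (1).

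A deck transformation commutes with $G$. It therefore preserves every Killing field, acts factor by factor, and acts as $\pm\mathrm{id}$ on each sphere $M_i$. It multiplies $h^{(i)}$ by the corresponding sign. Since it preserves $h$,
$$h^{(i)}\ne0\ \Longrightarrow\ M=M_i\times M'\text{ isometrically}.\tag{7}$$
Conversely, $\mathcal O^p(S^m)\ne0$ gives non-potential zero-energy tensors on $S^m\times M'$. ∎

## 4. The limit tensor

Suppose Theorem A fails. Then there are metrics $g_j\to g_0$ in $C^2$, isospectral but not isometric to $g_0$.

By (F6), a subsequence converges smoothly modulo diffeomorphisms. Its limit is isometric to $g_0$, by uniqueness of Gromov–Hausdorff limits and the Myers–Steenrod theorem. Using (F6) again, we may assume
$$g_j=g_0+h_j,\qquad h_j\to0\text{ in }C^\infty,\qquad\operatorname{div}h_j=0,\qquad\varepsilon_j:=\|h_j\|_{L^2}>0.$$

Write $dv_g=e^{\phi}dv_{g_0}$. The operator $H_g=e^{\phi/2}\Delta_ge^{-\phi/2}$ is self-adjoint on $L^2(M,g_0)$ and has the spectrum of $\Delta_g$. Explicitly,
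$$H_g-\Delta=-\operatorname{div}\big((g^{-1}-g_0^{-1})\,d\,\cdot\big)+\tfrac12\operatorname{div}(g^{-1}d\phi)+\tfrac14|d\phi|_g^2 .$$
Its linearization at $g_0$ in the direction $h$ is
$$L_hu=\operatorname{div}(h\nabla u)-\tfrac14(\Delta\operatorname{tr}h)\,u.$$
Put $H_j=H_{g_j}$ and $A_j=H_j-\Delta$. For an eigenvalue $\lambda$, let $R_\lambda$ be the reduced resolvent of $\Delta$. It is zero on $\ker(\Delta-\lambda)$ and equals $(\Delta-\lambda)^{-1}$ on the orthogonal complement.

**Proposition 6.** *After passing to a subsequence:*

1. *$h_j/\varepsilon_j$ converges in $C^\infty$ to a divergence-free tensor $h\ne0$. Hence the coefficients of $A_j/\varepsilon_j$ converge smoothly to those of $L_h$.*
2. *$|\tau_\omega(A_j)|\le C\varepsilon_j^2(1+|\omega|)^2$ for all $j$ and $\omega$.*
3. *There is a $G$-invariant differential operator $B$ of order at most 2 such that, for all $\omega\in\Lambda^+$,*
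$$q_\omega(h):=\tau_\omega\big(L_hR_{\lambda(\omega)}L_h\big)=\tau_\omega(B).$$

*Proof.* Let $\lambda=\lambda(\omega)$, and let $R^j_\lambda$ be the reduced resolvent of $H_j$. By isospectrality, $R^j_\lambda=f(H_j)$ and $R_\lambda=f(\Delta)$ for one continuous function $f$ vanishing at infinity. Since $H_j\to\Delta$ in the norm resolvent sense, $R^j_\lambda\to R_\lambda$ in norm.

For $e\in V_\omega$ we have $A_je=(H_j-\lambda)e$. Hence
$$\tau_\omega(A_j)=\tau_\omega(A_jR_\lambda^jA_j).\tag{8}$$
For fixed $\omega$, the right side is $O(\|h_j\|_{H^2}^2)$. The invariant operators of order at most 2 form a finite-dimensional space, and finitely many of the functionals $\tau_\omega$ separate its points. Thus
$$\bar A_j=O(\|h_j\|^2_{H^2}),\qquad\bar h_j=O(\|h_j\|_{H^2}^2),\tag{9}$$
where the second estimate follows by taking principal symbols.

Fix $k\ge3$ and expand $0=a_k(g_0+h_j)-a_k(g_0)$ in $h_j$.

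*Linear term.* It is a $G$-invariant functional, so it depends only on $\bar h_j$. By (9) it is $O(\|h_j\|_{H^2}^2)$.

*Quadratic term.* By (F5) it equals
$$(k^2-k-1)\|\nabla^{k-2}\mathrm{scal}'(h_j)\|^2+2\|\nabla^{k-2}\mathrm{Ric}'(h_j)\|^2$$
plus terms with at most $2k-1$ derivatives in total. After integration by parts, those terms are $O(\|h_j\|_{H^k}\|h_j\|_{H^{k-1}})$. For divergence-free $h$, modulo terms of order zero,
$$\mathrm{scal}'(h)=\Delta\operatorname{tr}h,\qquad2\mathrm{Ric}'(h)=\nabla^*\nabla h-\nabla^2\operatorname{tr}h.$$
By elliptic estimates, the quadratic term is at least $c_k\|h_j\|^2_{H^k}-C_k\|h_j\|^2_{H^{k-1}}$ with $c_k>0$.

*Remainder.* It is a sum of integrals of products of at least three factors $\nabla^ih_j$, with at most $2k$ derivatives in total and with coefficients smooth in $(x,h_j(x))$. Integrate by parts until no factor carries more than $k$ derivatives. This bounds the remainder by $C_k\|h_j\|_{C^k}\|h_j\|_{H^k}^2$.

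For large $j$ the remainder is absorbed by the quadratic term. Interpolation then gives $\|h_j\|_{H^k}\le C_k\varepsilon_j$ for every $k$, and a diagonal subsequence satisfies (1). By (9), $\bar A_j/\varepsilon_j^2$ is bounded, which gives (2). Let $B$ be a subsequential limit of $\bar A_j/\varepsilon_j^2$. Dividing (8) by $\varepsilon_j^2$ gives (3). ∎

## 5. The limit tensor has zero energy

We show that a nonzero integral of $h$ over a closed geodesic would force a suitably chosen high eigenvalue to move down. Write $\langle\nu\rangle=1+|\nu|$.

**Lemma 7.** *Let $L=-\operatorname{div}(b\nabla\,\cdot)+w$, where $b$ is a smooth real symmetric tensor and $w$ is a smooth real function.*

(a) *For every $m$,*
$$\|P_{\omega+\nu}LP_\omega\|\le C_m\langle\omega\rangle^2\langle\nu\rangle^{-m},$$
*uniformly for $(b,w)$ in a $C^\infty$-bounded set.*

(b) *Let $\xi\in\Gamma\setminus\{0\}$, and let $\omega=N\xi+O(1)\in\Lambda^+$ along a sequence of real numbers $N\to\infty$. Put $\gamma_x(t)=x\exp(t\xi)o$. Then*
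$$\frac1{d_\omega N^4}\sum_{\nu\perp\xi}\|P_{\omega+\nu}LP_\omega\|_{HS}^2\longrightarrow\int_G\Big|\int_0^1b(\dot\gamma_x,\dot\gamma_x)\,dt\Big|^2dx.$$

*Proof.* We use the elementary bound
$$\|Lu\|\le C\big(\|b\|_{C^1}+\|w\|_{C^0}\big)\|(1+\Delta)u\|.\tag{10}$$

(a) The map $(b,w)\otimes u\mapsto Lu$ is equivariant. If $V_{\omega+\nu}$ occurs in $U\otimes V_\omega$ with $U$ irreducible, then $\nu$ is a weight of $U$. The Casimir eigenvalue of $U$ is then at least $|\nu|^2$.

By (F2), $P_{\omega+\nu}LP_\omega$ therefore depends only on the part of $(b,w)$ on which $\Delta_L\ge|\nu|^2$. That part has $C^1$-norm $O(\langle\nu\rangle^{-m})$ for every $m$. Apply (10).

(b) The square roots of both sides are seminorms in $(b,w)$. By (10) they are bounded by a multiple of the $C^1$-norm, uniformly in $N$. So we may assume that $(b,w)$ is $G$-finite. Then only finitely many $\nu$ contribute. Also $f_x(t)=b(\dot\gamma_x,\dot\gamma_x)$ is a trigonometric polynomial of period 1, of degree bounded independently of $x$.

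Put
$$\beta_\nu=d_\omega^{-1}N^{-4}\|P_{\omega+\nu}LP_\omega\|^2_{HS},\qquad D(\nu)=\lambda(\omega+\nu)-\lambda(\omega).$$
The operator $B_k=(\operatorname{ad}\Delta)^kL$ has order at most $k+2$. Its symbol of that order at $x\cdot\xi$ has modulus $2^k|f_x^{(k)}(0)|$. Apply (F1) to $B_k^*B_k$:
$$\sum_\nu\beta_\nu\Big(\frac{D(\nu)}{2N}\Big)^{2k}\longrightarrow\int_G|f_x^{(k)}(0)|^2dx=\sum_{l\in\mathbb Z}(2\pi l)^{2k}\int_G|\hat f_x(l)|^2dx .$$
The last equality uses invariance of Haar measure and Parseval's identity.

The $\beta_\nu$ are bounded, and $D(\nu)/2N\to\langle\nu,\xi\rangle\in2\pi\mathbb Z$. Choose an even polynomial that equals 1 at 0 and vanishes at the finitely many nonzero points of $2\pi\mathbb Z$ occurring on either side. The corresponding combination of these limits is (b). ∎

If $M$ is reducible, distinct eigenvalues can be extremely close. The next lemma finds a scale at which they fall into well separated clusters.

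**Lemma 8.** *Fix $y\in\mathbb R^d$, $C_0>0$ and $k\ge4$. There is $\delta>0$ such that, for every small $\varepsilon>0$, some $N\in[\varepsilon^{-\delta},\varepsilon^{-1/4}]$ has the following property:*
$$a\in\mathbb Z^d,\quad|a|\le C_0N^2,\quad|y\cdot a|\le\varepsilon^2N^k\quad\Longrightarrow\quad|y\cdot a|\le\varepsilon^2N^3 .$$

*Proof.* Let $W(T)$ be the real span of $\{a\in\mathbb Z^d:|a|\le T,\ |y\cdot a|\le\varepsilon^2T\}$. Put $b=k(d+1)$, $\delta=b^{-d-1}$, and $T_i=\varepsilon^{-\delta b^i}$ for $0\le i\le d+1$.

The $d+2$ subspaces $W(T_i)$ are nested, so $W(T_i)=W(T_{i+1})$ for some $i\le d$. Set $T=T_i$ and $N=T^{d+1}$. Then $N^k=T_{i+1}\le\varepsilon^{-1}$, so $N$ lies in the stated range.

For small $\varepsilon$, any $a$ as in the hypothesis lies in $W(T_{i+1})=W(T)$. Expand it in a basis chosen from the integer generators of $W(T)$. By Cramer's rule the coefficients are $O(N^2T^{d-1})$. Hence
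$$|y\cdot a|\le C\varepsilon^2N^2T^d=C\varepsilon^2N^3/T\le\varepsilon^2N^3.\qquad∎$$

**Proposition 9.** *The tensor $h$ of Proposition 6 has zero energy.*

*Proof.* Suppose not. Then for some dominant $\xi\in\Gamma\setminus\{0\}$, the limit in Lemma 7(b) for $L=L_h$ is positive. We drop the index $j$ and take it large. The positive constants $c,C$ below do not depend on $j$.

**Step 1: choice of the eigenvalue.** In a basis of $\Lambda$, the function $\lambda$ is a fixed real quadratic polynomial in integer coordinates. So differences of eigenvalues at most $(|\xi|^2+1)N^2$ have the form $y\cdot a$, with $y$ fixed, $a$ integral and $|a|\le C_0N^2$. Choose $N$ by Lemma 8 with $k=n+4$. Then
$$N\ge\varepsilon^{-\delta}\to\infty,\qquad\eta:=\varepsilon N^2\to0.$$

Choose $\omega^0\in\Lambda^+$ at bounded distance from $N\xi$. Let $\omega$ minimize $\lambda$ on $\Lambda^+\cap(\omega^0+\xi^\perp)$. The component of $\omega+\rho$ orthogonal to $\xi$ is no longer than that of $\omega^0+\rho$, so $\omega=N\xi+O(1)$.

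Write $\lambda=\lambda(\omega)$. By the choice of $N$,
$$\text{no eigenvalue lies in }\big[\lambda-\varepsilon^2N^{n+4},\ \lambda-\varepsilon^2N^3\big).\tag{11}$$
We have $D(\nu)=2N\langle\xi,\nu\rangle+|\nu|^2+O(|\nu|)$ and $\langle\xi,\nu\rangle\in2\pi\mathbb Z$. So for $|\nu|\le N^{1/3}$ with $\omega+\nu\in\Lambda^+$:

- if $\nu\not\perp\xi$, then $|D(\nu)|\ge N$;
- if $\nu\perp\xi$, then $0\le D(\nu)=|\nu|^2+O(|\nu|)$, the sign coming from the minimality of $\omega$.

In particular, in this range $|D(\nu)|\ge1$ whenever $|\nu|$ exceeds a constant $r_0$.

Let $Q=\sum_{|\nu|\le N^{1/3}}P_{\omega+\nu}$. Let $Q_-$ be the part of this sum with $D(\nu)<0$, so that $\Delta-\lambda\le-N$ on its range. By (10), $\|AQ\|\le C\eta$.

**Step 2: a test vector.** By Lemma 7 and Proposition 6(1), there is a fixed finite set $S\subset\Lambda\cap\xi^\perp$ such that $Q_0=\sum_{\nu\in S}P_{\omega+\nu}$ satisfies
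$$\|Q_0AP_\omega\|^2_{HS}\ge c\,\eta^2d_\omega .$$
Let $D_0$ be a uniform bound for $D$ on $S$, and put $t=1/(D_0+1)$. For a unit vector $e\in V_\omega$, set $\psi=Q_0Ae$ and $\varphi=e-t\psi$. Then
$$\langle(H-\lambda)\varphi,\varphi\rangle\le\langle Ae,e\rangle-2t\|\psi\|^2+t^2(D_0+1)\|\psi\|^2=\langle Ae,e\rangle-t\|\psi\|^2 .$$
Average over an orthonormal basis of $V_\omega$. By Proposition 6(2), $\tau_\omega(A)=O(\eta^2/N^2)$. So for some $e$,
$$\langle(H-\lambda)\varphi,\varphi\rangle\le-c\eta^2,\qquad\|\varphi\|=1+O(\eta),\qquad Q_-\varphi=0.$$

**Step 3: an approximate eigenfunction.** For $z\in\operatorname{Ran}Q_-$,
$$\langle(H-\lambda)(\varphi+z),\varphi+z\rangle\le-c\eta^2+C\eta\|z\|-\tfrac N2\|z\|^2\le-c'\eta^2\|\varphi+z\|^2$$
with $c'>0$. Let $E$ be the $(\operatorname{rank}Q_-+1)$-th smallest eigenvalue of $Q(H-\lambda)Q$ on $\operatorname{Ran}Q$. The corresponding eigenvalue of $Q(\Delta-\lambda)Q$ is 0. The min–max principle gives
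$$-C\eta\le E\le-c'\eta^2=-c'\varepsilon^2N^4.\tag{12}$$

Let $u$ be a unit eigenvector for $E$. For $|\nu|\le N^{1/3}$,
$$(D(\nu)-E)P_{\omega+\nu}u=-P_{\omega+\nu}Au.\tag{13}$$
In particular $\|Q_-u\|\to0$.

Put $\|f\|_m^2=\sum_\nu\langle\nu\rangle^{2m}\|P_{\omega+\nu}f\|^2$. Lemma 7(a), the inequality $\langle\nu\rangle\le\langle\nu'\rangle\langle\nu-\nu'\rangle$ and Young's inequality give $\|Au\|_m\le C_m\eta\|u\|_m$. Using (13) for $|\nu|>r_0$, we obtain
$$\|u\|_m\le(1+r_0)^m+2C_m\eta\|u\|_m .$$
So $\|u\|_m$ is bounded for each fixed $m$. Since $N\ge\varepsilon^{-\delta}$, a large fixed $m$ gives
$$\|(H-\lambda-E)u\|=\|(1-Q)Au\|\le C_m\eta N^{-m/3}\le\varepsilon^3.\tag{14}$$

**Step 4: use of isospectrality.** Let $\Pi$ and $\Pi'$ be the spectral projections of $\Delta$ and $H$ for the eigenvalues below $\lambda-\varepsilon^2N^3$. They have the same rank $r$, and $r=O(N^n)$ by Weyl's law.

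Let $u_l$ be an orthonormal eigenbasis of $H$ with increasing eigenvalues $\mu_l$. Put $p_l=\|\Pi u_l\|^2$, so that $\sum p_l=r$. By isospectrality, $\operatorname{Tr}(\Pi\Delta)=\sum_{l\le r}\mu_l$. Therefore
$$\operatorname{Tr}(\Pi A)=\sum_{l>r}\mu_lp_l-\sum_{l\le r}\mu_l(1-p_l)\ge(\mu_{r+1}-\mu_r)\,\|\Pi'(1-\Pi)\|_{HS}^2 .$$
By Proposition 6(2), the left side is $O(\varepsilon^2N^{n+2})$. By (11), $\mu_{r+1}-\mu_r\ge\varepsilon^2(N^{n+4}-N^3)$. Hence $\|\Pi'(1-\Pi)\|\to0$.

Since $\Pi u=Q_-u\to0$, it follows that $\|\Pi'u\|\to0$. On the range of $1-\Pi'$, (12) gives
$$H-\lambda-E\ge c'\varepsilon^2N^4-\varepsilon^2N^3\ge\varepsilon^2 .$$
Thus $\|(H-\lambda-E)u\|\ge\varepsilon^2/2$, contradicting (14). ∎

If $M$ has no sphere as a Riemannian factor, Proposition 9 and Theorem B give $h=0$. This contradicts Proposition 6 and proves Theorem A in that case.

## 6. Sphere factors

We eliminate the remaining tensors in (1) using Proposition 6(3).

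Let $S=S^m$, $m\ge2$, with eigenspaces $\mathcal H_k$, eigenvalues $\lambda_k$ and multiplicities $d_k$. Write $\tau_k$, $R_k$ and $q_k$ for the corresponding objects on $S$. Call a sequence *affine* if it has the form $c+c'\lambda_k$. We identify 1-forms with vector fields, which act on functions by differentiation.

Let $H(s)=\Delta+sL_1+s^2L_2+\cdots$ be a smooth family of self-adjoint Laplace-type operators on $S$. Suppose $L_1$ anticommutes with the antipodal map. Then $P_kL_1P_k=0$, and Duhamel's formula gives
$$\operatorname{Tr}e^{-tH(s)}=\operatorname{Tr}e^{-t\Delta}-s^2t\sum_kd_k\delta_ke^{-t\lambda_k}+O(s^3),\qquad\delta_k=\tau_k(L_2-L_1R_kL_1).\tag{15}$$
Here $\delta_0$ is the $s^2$-coefficient of the lowest eigenvalue. The sequence $\tau_k(L_2)$ is affine, because an invariant operator of order at most 2 on $S$ has the form $c+c'\Delta$.

**Lemma 10.** *Let $\theta_1,\dots,\theta_r\in\mathcal O^1(S)$ be real. If $\sum_a\tau_k(\theta_aR_k\theta_a)$ is affine, then every $\theta_a$ vanishes.*

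*Proof.* Apply (15) to the connection Laplacians
$$(d+is\theta_a)^*(d+is\theta_a)=\Delta-2is\theta_a+s^2|\theta_a|^2$$
and sum over $a$. The summed sequence $\delta_k$ equals $c+c'\lambda_k$. Since vector fields annihilate constants, $c=\delta_0$ is the mean value of $\sum_a|\theta_a|^2$.

The first two heat coefficients do not depend on $s$. Hence
$$t\sum_kd_k(c+c'\lambda_k)e^{-t\lambda_k}=O(t^{2-m/2})\qquad(t\to0).$$
The term of order $t^{-m/2}$ gives $c'=0$. The term of order $t^{1-m/2}$ then gives $c=0$. ∎

The next lemma is a second-order form of Tanno's theorem [Ta].

**Lemma 11.** *Let $h\in\mathcal O^2(S)$ be real. If $q_k(h)$ is affine, then $h=0$.*

*Proof.* Scale $S$ to curvature 1. For the family $H_{g_S+sh}$, the sequence $\delta_k$ is affine. The lowest eigenvalue stays zero, so $\delta_k=c'\lambda_k$. For the rescaled family
$$g(s)=(1+c's^2)(g_S+sh),$$
all $\delta_k$ vanish. By (15), $a_0,a_1,a_2$ are constant along $g(s)$ up to $O(s^3)$.

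Let $W$ be the curvature tensor minus the algebraic curvature tensor of constant curvature 1. Its contractions are $z=\mathrm{Ric}-(m-1)g$ and $\zeta=\mathrm{scal}-m(m-1)$. Primes on these tensors denote derivatives at $s=0$. Modulo multiples of $a_0$ and $a_1$, the invariant $a_2$ equals $\int(5\zeta^2-2|z|^2+2|W|^2)$. Hence
$$\int\big(5\zeta'^2-2|z'|^2+2|W'|^2\big)=0.\tag{16}$$

Consider the functionals
$$\mathcal S(g)=\int\big(\mathrm{scal}-(m-1)(m-2)\big),\qquad\mathcal G(g)=\int\big(|W|^2-4|z|^2+\zeta^2\big).$$
Both are critical at $g_S$. The gradient of the Hilbert action $\mathcal S$ is $-(z-\frac12\zeta g)$.

Modulo multiples of $a_0$ and $a_1$, $\mathcal G$ is the Gauss–Bonnet functional $\int(|\mathrm{Rm}|^2-4|\mathrm{Ric}|^2+\mathrm{scal}^2)$. Its gradient is therefore a divergence-free tensor given by a universal polynomial in the curvature, without derivatives [Lo]. The part of this polynomial that is linear in $W$ has the form $az+b\zeta g$.

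The contracted Bianchi identity gives $\operatorname{div}z=\frac12d\zeta$, and variations of $g_S$ can have nonconstant linearized scalar curvature. So $b=-a/2$. Thus the Hessian of $\mathcal G$ at $g_S$ is a multiple of the Hessian of $\mathcal S$.

Since $\mathcal S(g(s))$ is constant up to $O(s^3)$, both Hessians vanish on $(h,h)$. Therefore
$$\int\big(|W'|^2-4|z'|^2+\zeta'^2\big)=0.$$
Subtracting twice this from (16) gives $\int(3\zeta'^2+6|z'|^2)=0$.

So $\mathcal Eh=2z'=0$, and $h$ satisfies (6) with $\kappa=m-1$. On trace-free tensors on the unit sphere, $\Delta_L=\nabla^*\nabla+2m$. Hence $\nabla^*\nabla h+2h=0$, and $h=0$. ∎

**End of the proof of Theorem A.** By Proposition 9, (1) and (7), $h=\sum_lh^{(l)}$. The sum runs over sphere factors $M_l$ that split off $M$, and
$$h^{(l)}=b_l+\sum_a\theta^l_a\cdot X^l_a,\qquad b_l\in\mathcal O^2(M_l),\quad\theta_a^l\in\mathcal O^1(M_l),$$
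where $X_a^l$ is a real basis of $\mathcal K_l$.

The antipodal map of $M_l$ commutes with every $P_\omega$ and $R_\lambda$. It changes the sign of $h^{(l)}$ and fixes the other summands. So there are no cross terms:
$$q_\omega(h)=\sum_lq_\omega(h^{(l)}).$$

Write $M=M_l\times M'$ and $V_\omega=\mathcal H_{k_l}\otimes V_{\omega'}$. Then
$$L_{h^{(l)}}=L_{b_l}\otimes1+2\sum_a\theta_a^l\otimes X_a^l .$$
This operator preserves $C^\infty(M_l)\otimes V_{\omega'}$, on which $R_{\lambda(\omega)}=R_{k_l}\otimes1$. The operator $L_{b_l}$ is real symmetric and $\theta^l_a$ is real skew-symmetric, so the mixed terms cancel in the trace. We obtain
$$q_\omega(h^{(l)})=q_{k_l}(b_l)+4\sum_{a,b}\tau_{k_l}\big(\theta^l_aR_{k_l}\theta^l_b\big)\,\tau_\omega\big(X^l_aX^l_b\big).\tag{17}$$

Now fix an index $i$ and write $\omega=(k,\omega')$ for the splitting $M=M_i\times M'$. Hold $\omega'$ fixed and let $k$ vary.

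For any differential operator $B$ of order at most 2 on $M$, the sequence $\tau_{(k,\omega')}(B)$ is affine. Indeed, its partial trace over $V_{\omega'}$ is a differential operator of order at most 2 on $M_i$. So $q_\omega(h)$ is affine, by Proposition 6(3). So is each $q_\omega(h^{(l)})$ with $l\ne i$, by (17). Hence $q_{(k,\omega')}(h^{(i)})$ is affine for every $\omega'$.

Taking $\omega'=0$ in (17) shows that $q_k(b_i)$ is affine. By Lemma 11, $b_i=0$.

The real symmetric forms $(X,X')\mapsto-\tau_{\omega'}(XX')$ on $\mathcal K_i$ are positive semidefinite. A nonzero Killing field acts nontrivially on some $V_{\omega'}$, so a finite sum of these forms is positive definite. Choose the basis $X_a^i$ orthonormal for that sum, and add the corresponding equations (17). We find that $\sum_a\tau_k(\theta^i_aR_k\theta^i_a)$ is affine. By Lemma 10, every $\theta_a^i$ vanishes.

Thus $h^{(i)}=0$ for all $i$, so $h=0$. This contradicts Proposition 6 and proves Theorem A. ∎
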